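\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\End}{\operatorname{End}}

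\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}
\newtheorem{maincor}[mainth]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform boundedness for polarized endomorphisms]{Uniform boundedness for polarized endomorphisms and applications over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polarized endomorphism of a projective variety over the function field $K$ of a complex curve. We show that a bounded iterate of $f$ sends all $K$-rational preperiodic points into an invariant isotrivial subvariety of bounded degree. The bounds depend only on the ambient dimension, on the degrees of the variety and of the map, and on the gonality of $K$.

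For endomorphisms of $\bP^N$, with $N$ arbitrary, we obtain:
\begin{itemize}
\item the geometric uniform boundedness conjecture, that is, the analogue over $K$ of the conjecture of Morton and Silverman,
\item the dynamical Lang--Silverman conjecture over $K$: the canonical height of a rational point with dense orbit is at least a uniform multiple of the moduli height of $f$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $N\geq1$ and $d>1$, and let $\End_d^N$ be the space of endomorphisms of $\bP^N$ of algebraic degree $d$. Its quotient $\mathrm{M}_d^N$ by conjugacy is an affine variety \cite{Levy,PST}. An endomorphism defined over the function field of a curve determines a curve in $\mathrm{M}_d^N$, which is reduced to a point exactly when the endomorphism is isotrivial.

When $N=1$, Gauthier, Okuyama and Vigny \cite{GOV} characterized the maps which are isotrivial or of Latt\`es type by the heights of their multipliers. They also quantified Ingram's theorem \cite{Ingram} that, away from the Latt\`es locus, the canonical heights of the critical points control the height in the moduli space. Two conjectures ask for a control of this kind for \emph{all} rational points. Morton and Silverman \cite{MS} predict a uniform bound on the number of rational preperiodic points. Silverman \cite[Conjecture 4.98]{Silverman}, following Lang, predicts that the canonical height of a wandering rational point is bounded from below by the moduli height.

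In this article we prove both predictions over complex function fields, in every dimension.

\paragraph*{Notations}
Let $K=\bC(B)$, where $B$ is a smooth connected projective curve. The \emph{gonality} $\gon(K)$ is the least degree of $K$ over a subfield $\bC(t)$. The height of a point of $\bP^N(K)$ is the degree of the corresponding map $B\to\bP^N$.

A \emph{polarized system} $(X,f,L)$ consists of a projective variety $X$, an ample line bundle $L$ and a morphism $f:X\to X$ with $f^*L\simeq L^{\otimes d}$ for some $d>1$. Its canonical height $\hat h_f$ vanishes at every preperiodic point. An irreducible subvariety of period $\ell$ is \emph{isotrivial} if its normalization, together with the lift of $f^\ell$, becomes isomorphic over $\bar K$ to a system defined over $\bC$. Periodic points are isotrivial. The \emph{degree} of a closed subset of $\bP^N$ is the sum of the degrees of its irreducible components.

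\subsection{Uniform boundedness of preperiodic points}

An isotrivial subvariety can carry infinitely many rational preperiodic points. Our main result says that there is no other obstruction to a uniform bound.

\begin{mainth}\label{tm:A}
For all integers $N,\delta,D\geq1$ and $d>1$, there is an integer $C$ with the following property. Assume $\gon(K)\leq D$. Let $X\subset\bP^N_K$ be a subvariety of degree at most $\delta$, and let $f:X\to X$ be a morphism with $f^*\cO_X(1)\simeq\cO_X(d)$. Then there is a closed subset $V\subset X$ of degree at most $C$ such that
\begin{enumerate}
\item $f(V)=V$ and all the components of $V$ are isotrivial,
\item $f^C(z)\in V$ for every $z\in X(K)$ with $\hat h_f(z)=0$.
\end{enumerate}
In particular, if $f$ has no isotrivial periodic subvariety of positive dimension, the number of preperiodic points in $X(K)$ is bounded in terms of $N,\delta,d$ and $D$.
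\end{mainth}

The following consequence is the Geometric Uniform Boundedness Conjecture, in the form stated by Ji and Xie \cite{JX}.

\begin{maincor}\label{cor:B}
Let $f\in\End_d^N(K)$ be non-isotrivial and let $D\geq1$. The set of preperiodic points $z\in\bP^N(\bar K)$ with $\gon(K(z))\leq D$ is not Zariski dense. If $f$ has no isotrivial periodic subvariety of positive dimension, which is automatic when $N=1$, the cardinality of this set is bounded in terms of $N$, $d$ and $D$.
\end{maincor}

For one fixed map, Theorem~\ref{tm:A} is the geometric Northcott property. It is due to Benedetto \cite{Benedetto} and Baker \cite{Baker} on $\bP^1$, and to Chatzidakis--Hrushovski \cite{CH} and Gauthier--Vigny \cite{GV} in higher dimension. The new point is the uniformity.

Doyle and Poonen \cite{DP} proved uniform boundedness in the family $z^d+c$, and Looper \cite{Looper} treated polynomials assuming the $abcd$ conjecture. Ji and Xie \cite{JX} proved it along each fixed curve of $\mathrm M_d^1$, and along each fixed curve of $\mathrm M_d^N$ on which bifurcations occur, with bounds depending on the curve. For abelian varieties, the torsion conjecture over $K$ was settled by Looper and Yap \cite{LY}, and Gao and Gu \cite{GG} gave a second proof. We do not use these results. Applied to multiplication by $2$, and combined with Zarhin's trick, Theorem~\ref{tm:A} gives another proof of the torsion bound for abelian varieties without isotrivial factor.

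\subsection{The canonical height and the moduli height}

Fix a closed embedding of $\mathrm M_d^N$ in an affine space. For $f\in\End^N_d(K)$, let $h_{\mathrm M}(f)$ be the height of the point $[f]\in\mathrm M_d^N(K)$. It is positive if and only if $f$ is not isotrivial.

\begin{mainth}\label{tm:C}
There are $c>0$ and $C\geq 1$, depending only on $N$, $d$, $D$ and the embedding, with the following property. If $\gon(K)\leq D$ and $f\in\End_d^N(K)$ is not isotrivial, the set
\[\{z\in\bP^N(K):\hat h_f(z)\leq c\,h_{\mathrm M}(f)\}\]
lies in a proper closed subset $V$ of degree at most $C$ with $f(V)\subset V$. In particular, $\hat h_f(z)>c\,h_{\mathrm M}(f)$ for every $z\in\bP^N(K)$ whose orbit is Zariski dense.
\end{mainth}

The analogous lower bound is due to Hindry and Silverman \cite{HS} for elliptic curves, and to Looper and Yap \cite{LY} for abelian varieties. Our constants are not effective. The proofs use characteristic $0$ and the derivation of $K$, and they give no information over number fields.

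\subsection{Small points and the cotangent bundle}

A Weil restriction brings us to $K=\bC(t)$. Given a sequence of counterexamples, we normalize the heights and take a limit along an ultrafilter. Both devices appear in \cite{LY}, and the limit is a globally valued field in the sense of Ben Yaacov and Hrushovski. We then have to show that a system with a dense set of rational points of negligible height has itself negligible height.

A rational point is a rational curve in the total space of the family, and differential forms can be evaluated along it. The proof has three steps.
\begin{enumerate}
\item The cotangent bundle of the total space has no positive subsheaf, once we divide by the forms which vanish along the small points.
\item These forms lead to an invariant foliation, and the conormal bundle of an invariant foliation has non-positive degree. Together with the first step, this shows that the relative canonical bundle has non-positive degree.
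\item Direct images of adjoint bundles are semipositive. This forces all the projective invariants of small points to have negligible height.
\end{enumerate}
The first step rests on Siu's bigness criterion, which we use in the manner of Yuan \cite{Yuan}; the same criterion is used in \cite{GOV} to compare heights. The idea of bounding curves by symmetric differentials and foliations goes back to Bogomolov \cite{Bogomolov}, as does the covering trick which ends the second step.

\subsection*{Structure of the paper}
Section~\ref{sec:back} sets up the limit, states the descent theorem and proves the key height estimate. Section~\ref{sec:fol} deals with invariant foliations and Section~\ref{sec:cot} with the cotangent bundle. The descent theorem is proved in Section~\ref{sec:descent}, and the results above are deduced from it in Section~\ref{sec:appl}.

\section{Background and key height estimates}\label{sec:back}

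Line bundles are written additively and are identified with their pull-backs. The letter $d$ is the degree and $\rd$ is the exterior derivative.

\subsection{The canonical degree}\label{sec:one}

Let $(Y,f,L)$ be a polarized system over $\bC(t)$. Assume that $Y$ is normal and geometrically integral of dimension $n\geq1$, and that $L$ is very ample. A \emph{model} of $Y$ is a smooth projective complex variety $\cY$ with function field $\bC(t)(Y)$ such that $t:\cY\to\bP^1$ is a morphism whose generic fiber maps to $Y$. We write $\Phi$ for the class of a fiber of $t$.

Choose a globally generated extension $\cL_0$ of $L$ to a model. The $\bQ$-line bundle $\cL_m:=d^{-m}(f^m)^*\cL_0$ is defined on a higher model and is semi-ample. The difference $f^*\cL_0-d\cL_0$ is represented by a vertical divisor, which lies between $-H$ and $H$ for some effective divisor $H$ on $\bP^1$. Summing a geometric series gives
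\begin{equation}\label{eq:approx}
-d^{-m}H\leq\cL_{m'}-\cL_m\leq d^{-m}H\qquad(m'\geq m).
\end{equation}
Hence the intersection numbers involving $\cL_m$ converge as $m\to\infty$. We denote the limits by writing $\bL$ in place of $\cL_m$. We have $\hat h_f(z)=\bL\cdot z$ for $z\in Y(\bC(t))$. Also $\bL^{n+1}=0$, because $f^*$ multiplies this number both by $d^n$ and by $d^{n+1}$. For a line bundle $\cM$ on a model, set
\[\alpha(\cM):=\frac{\bL^n\cdot\cM}{(L^n)}.\]
This degree is non-negative on effective divisors, and $\alpha(\Phi)=1$.

\subsection{Sequences of systems and the descent theorem}

Fix a non-principal ultrafilter on $\mathbb N$. Limits, the symbols $O$ and $o$, and the words ``almost all $i$'' refer to it. Let $K^*$ be the ultrapower of $\bC(t)$. Varieties, morphisms and line bundles over $K^*$ are the same as sequences of such objects of bounded degree over $\bC(t)$. We denote the terms of these sequences by the subscript $i$.

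Fix positive numbers $h_i\to\infty$, and put
\[\bK:=\{x\in K^*:\deg x_i=O(h_i)\},\qquad \bk:=\{x\in K^*:\deg x_i=o(h_i)\}.\]
These are fields containing $\bC(t)$, and $\bK$ is stable under the derivation $x\mapsto x'=\rd x/\rd t$.

Let $(Y,f,L)$ be a polarized system over $\bK$, with $Y$ normal and geometrically integral of dimension $n\geq1$, and $L$ very ample. A point $z\in Y(K^*)$ is \emph{small} if $\hat h_{f_i}(z_i)=o(h_i)$. Let $Z$ be the set of small points. It satisfies $f(Z)\subset Z$. A \emph{frame} of a projective space of dimension $M$ is a set of $M+2$ points in general position; it determines coordinates.

\begin{theorem}\label{tm:descent}
Assume that $Z$ is Zariski dense. Embed $Y$ by the complete linear system of $L$, using coordinates determined by a frame contained in $Z$. Then all the points of $Z$ have coordinates in $\bk$, and $Y$ and $f$ are defined over $\bk$.
\end{theorem}

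The proof ends in Section~\ref{sec:descent}. We first describe the models on which it takes place.

A \emph{base} is a smooth projective complex variety $S$ with an inclusion $\bC(S)\subset\bK$. We require that $(Y,f,L)$ be defined over $\bC(S)$, that $t$ be a morphism on $S$, and that $\bC(S)$ contain the element $(t^{\lceil h_i\rceil})_i$. The inclusion is given by morphisms $c_i:\bP^1\to S$. Any given proper closed subset of $S$ fails to contain $c_i(\bP^1)$ for almost all $i$. For a line bundle $\cN$ on $S$, the number
\[\gamma(\cN):=\lim_i\,\deg(c_i^*\cN)/h_i\]
is finite, and it is positive if $\cN$ is ample.

A \emph{model} is now a smooth projective complex variety $\cX$ with a morphism $\pi:\cX\to S$ to a base, whose generic fiber is a resolution of $Y$. A \emph{higher} model is one which dominates $\cX$, possibly over a larger base. Any finite set of rational functions on $Y$ over $\bK$ is defined on some model.

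The construction of $\cL_m$ and the estimate \eqref{eq:approx} hold in this setting, with $H$ an effective ample divisor on a base. In particular the canonical and the naive heights differ by $O(h_i)$, so that $Z\subset Y(\bK)$.

Let $\cW\to S$ be projective, with $\cW$ integral and with geometrically integral generic fiber $W$ of dimension $e\geq1$. Let $\cW_i$ be the main component of $\cW\times_S\bP^1$. For line bundles $\cM_j$ on $\cW$, we set
\[\cM_0\cdots\cM_e:=\lim_i\,(\cM_0\cdots\cM_e\cdot\cW_i)/h_i.\]
A point $w\in W(\bK)$ gives curves $w_i:\bP^1\to\cW$, and we set $\cM\cdot w:=\lim\deg(w_i^*\cM)/h_i$. A property holds for a \emph{general} point if it holds outside a proper closed subset. For a general $z\in Z$, \eqref{eq:approx} gives
\begin{equation}\label{eq:small}
0\leq\cL_m\cdot z\leq d^{-m}\gamma(H).
\end{equation}
Finally, if $\alpha_i$ is the canonical degree of $(Y_i,f_i,L_i)$, we put
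\[\alpha(\cM):=\lim_i\alpha_i(\cM)/h_i=\bL^n\cdot\cM/(L^n)\]
for a line bundle $\cM$ on a model. This is unchanged by pull-back to higher models and is non-negative on effective divisors. It is therefore a movable curve class on each model. Degrees and slopes $\mu$ of torsion-free sheaves are taken with respect to $\alpha$.

\subsection{A uniform version of Siu's criterion}

\begin{lemma}\label{lm:siu}
The intersection numbers above are finite. If $\cA,\cB$ are nef $\bQ$-line bundles on $\cW$ with $\cA^{e+1}>(e+1)\cA^e\cdot\cB$, then $(\cA-\cB)\cdot w\geq0$ for a general $w\in W(\bK)$.
\end{lemma}

\begin{proof}
After blowing up $S$ we may assume that $\pi:\cW\to S$ is flat. Then $\cW_i=\cW\times_S\bP^1$, and for every line bundle $\cM$,
\[\chi(\cW_i,\cM)=\deg c_i^*\det R\pi_*\cM+\chi(W,\cM)=O(h_i).\]
A Hilbert polynomial of $\cW_i$ has degree at most $e+1$, so it is determined by a fixed finite set of values. Its coefficients are therefore $O(h_i)$. This proves the first assertion.

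Adding a small ample class to $\cA$ and $\cB$ and rescaling, we may assume that both are very ample. For $j$ large, $j\cA$ and $j\cA-\cB$ have no higher direct images on $S$, and their direct images are locally free, globally generated and compatible with base change. So these bundles have no higher cohomology on any $\cW_i$.

Let $E$ be a member of $|\cB|$ on $\cW_i$. For $l\geq0$, since $\cB$ is globally generated,
\[h^0(E,j\cA-l\cB)\leq h^0(E,j\cA)=\chi(\cW_i,j\cA)-\chi(\cW_i,j\cA-\cB).\]
Filtering by the order of vanishing along $E$, we get
\begin{align*}
h^0(\cW_i,j\cA-j\cB)&\geq\chi(\cW_i,j\cA)-j\big(\chi(\cW_i,j\cA)-\chi(\cW_i,j\cA-\cB)\big)\\
&=\frac{j^{e+1}}{(e+1)!}\big(\cA^{e+1}-(e+1)\cA^e\cB\big)\cdot\cW_i+O(j^eh_i).
\end{align*}
This is positive for one large $j$ and almost all $i$. We obtain non-zero sections $s_i$ of $j(\cA-\cB)$ on $\cW_i$, and they define a hypersurface of $W$ over $K^*$. The $\bK$-points of this hypersurface are not dense. For any other $w$, the section $w_i^*s_i$ is non-zero for almost all $i$, so $(\cA-\cB)\cdot w\geq0$.
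\end{proof}

\subsection{The key estimate}

Let $\cX$ be a model, let $\cW$ be as above, and let $\rho:\cW\to\cX$ be flat and projective of relative dimension $r$. Let $\xi$ be a $\rho$-ample line bundle, of degree $\nu$ on the fibers. By Riemann--Roch for $\rho$ and the projection formula,
\begin{equation}\label{eq:muxi}
\mu(\xi):=\lim_{j\to\infty}\frac{\mu(\rho_*(j\xi))}{j}=\frac{\xi^{r+1}\cdot\bL^n}{(r+1)\,\nu\,(L^n)}.
\end{equation}
When $\rho$ is the identity, $\xi$ is an arbitrary line bundle and $\mu(\xi)=\alpha(\xi)$.

\begin{proposition}\label{prop:key}
Let $c<\mu(\xi)$. Outside a proper closed subset of $W$, every point $w\in W(\bK)$ lying over a small point satisfies $\xi\cdot w\geq c$.
\end{proposition}

\begin{proof}
Choose a $\bQ$-line bundle $\cC$ on $S$ with $c<\gamma(\cC)<\mu(\xi)$. Choose $\cA_0$ on $\cX$ such that $\xi+\cA_0$ and $\cA_0+\cC$ are nef. For $a>0$, we pull $\cW$ back to a model carrying $\cL_m$ and set
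\[\cA:=\xi+\cA_0+a\cL_m,\qquad\cB:=\cA_0+\cC,\qquad e:=n+r.\]
As $m\to\infty$, the number $\cA^{e+1}-(e+1)\cA^e\cdot\cB$ tends to a polynomial in $a$. A product of $n+2$ classes coming from $\cX$ is zero, and $\bL^{n+1}=0$. So this polynomial has degree at most $n$. Since $(e+1)\binom en=(r+1)\binom{e+1}n$, the coefficient of $a^n$ is
\[\binom{e+1}{n}\big(\xi^{r+1}\cdot\bL^n-(r+1)\,\xi^r\cdot\cC\cdot\bL^n\big)
=\binom{e+1}{n}(r+1)\,\nu\,(L^n)\big(\mu(\xi)-\gamma(\cC)\big)>0.\]
We fix $a$ large, and then $m$ large. Lemma~\ref{lm:siu} and \eqref{eq:small} give
\[\xi\cdot w\geq\gamma(\cC)-a\,d^{-m}\gamma(H)\geq c\]
for a general $w$ lying over a small point.
\end{proof}

\section{The conormal bundle of an invariant foliation}\label{sec:fol}

In this section $(Y,f,L)$ is a single system over $\bC(t)$, as in \S\ref{sec:one}, and $F:=\bC(t)(Y)$. We prove an exact inequality, so that no uniformity is needed here.

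\begin{proposition}\label{prop:fol}
Let $\cJ\subset\Omega_{F/\bC}$ be an $F$-subspace such that
\[\rd\cJ\subset\cJ\wedge\Omega_{F/\bC},\qquad f^*\cJ\subset\cJ,\qquad\rd t\notin\cJ.\]
Then $\alpha\big(\det(\cJ\cap\Omega_\cY)\big)\leq0$ on every model $\cY$.
\end{proposition}

We rely on two classical facts about a smooth complex projective variety $X$.

\begin{fact}[Jouanolou \cite{Jouanolou}; see \cite{CMS} for any codimension]\label{fact:J}
A foliation on $X$ with no non-constant rational first integral has finitely many invariant prime divisors.
\end{fact}

\begin{fact}[Deligne, Timmerscheidt \cite{Timm}]\label{fact:D}
If $\cD$ is a simple normal crossing divisor and $P\in\mathrm{Pic}^0(X)$, every global section of $\Omega^q_X(\log\cD)\otimes P$ is closed for the unitary flat connection of $P$.
\end{fact}

\subsection{Logarithmic orders}

We may assume $q:=\dim\cJ\geq1$. Let $\beta$ be a $q$-form which generates $\det\cJ$. Let $y$ be a divisorial valuation of $F/\bC$, with uniformizer $x$. We denote by $\ord_y(\beta)$ the largest $j$ such that $x^{-j}\beta$ is regular at $y$, and by $a_y(\beta)$ the largest $j$ such that $x^{-j}\beta$ is logarithmic at $y$. The difference $a_y(\beta)-\ord_y(\beta)$ is $1$ if the divisor of $y$ is invariant by the foliation, and $0$ otherwise. Both orders are extended by homogeneity to positive multiples of $y$.

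Say that $y'$ is a \emph{preimage} of $y$ by $f^m$ if $y'(g\circ f^m)=y(g)$ for all $g\in F$. In characteristic $0$, the pull-back by $f^m$ sends a basis of the logarithmic forms at $y$ to a basis of the logarithmic forms at $y'$. Hence
\begin{equation}\label{eq:equiv}
a_{y'}((f^m)^*\beta)=a_y(\beta).
\end{equation}
Regular forms pull back to regular forms, and $(f^m)^*\beta=u_m\beta$ for some $u_m\in F^\times$. It follows that the preimages of a non-invariant valuation are non-invariant.

Let $\Theta:=\sum_E\ord_E(\beta)E$, where $E$ runs over the prime divisors of $\cY$, so that $\det(\cJ\cap\Omega_\cY)=\cO(\Theta)$. Dividing $\beta$ by a local equation of $\Theta$ gives a regular form. Thus
\begin{equation}\label{eq:order}
a_y(\beta)\geq y(\Theta)\quad\text{for every }y,
\end{equation}
with equality when $y$ is a non-invariant prime divisor of $\cY$.

\subsection{Proof of Proposition~\ref{prop:fol}}

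Assume by contradiction that $\alpha(\Theta)>0$.

\smallskip\noindent\emph{Step 1: removing the first integrals.}
The field $k:=\{g\in F:\rd g\in\cJ\}$ is algebraically closed in $F$ and does not contain $t$. Choose a model $\cY'$ above $\cY$ with a morphism to a projective model of $k$, and let $X$ be the generic fiber. This is a smooth geometrically integral variety over $k$.

The image $\cJ'$ of $\cJ$ in $\Omega_{F/k}$ defines a foliation on $X$, of codimension $q'$ say. It has no non-constant first integral over $\bar k$, since the coefficients of the minimal polynomial over $F$ of a first integral lie in $k$. Write $\beta=\eta\wedge\beta'$, where $\eta$ generates $\det\Omega_{k/\bC}$. Along a prime divisor of $X$, the orders of $\beta$ are those of the relative form $\beta'$.

Let $\cD$ be the union of the invariant prime divisors of $X$, and of the prime divisors of $X$ whose valuation is trivial on $\bC(t)$ and is not given by a prime divisor of $Y$. By Fact~\ref{fact:J}, applied over $\bar k\simeq\bC$, this union is finite. After blowing up, and adding the exceptional divisors to $\cD$, we may assume that $\cD$ has simple normal crossings. Put
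\[A:=\sum_{E\subset X}a_E(\beta)E.\]
Then $\beta'$ identifies $\cO(A)$ with a subsheaf of $\Omega^{q'}_{X/k}(\log\cD)$.

\smallskip\noindent\emph{Step 2: pushing forward.}
Let $g_m:\cY_m\to\cY'$ be a morphism which represents $f^m$, with $\cY_m$ a model above $\cY'$. Set $\Theta_m:=d^{-mn}(g_m)_*\Theta$. We claim that
\begin{equation}\label{eq:equid}
\Theta_m\longrightarrow\alpha(\Theta)\Phi\quad\text{in }N^1(\cY')_{\mathbb R}.
\end{equation}
Products of $n$ very ample classes span the curve classes of $\cY'$. Let $\Gamma$ be such a product and put $\Gamma_m:=d^{-mn}g_m^*\Gamma$. This class is non-negative on big divisors, and
\[\Theta_m\cdot\Gamma=\Theta\cdot\Gamma_m,\qquad\Phi\cdot\Gamma_m=\Phi\cdot\Gamma,\qquad\bL\cdot\Gamma_m=d^{-m}\,\bL\cdot\Gamma.\]
Let $c<\alpha(\Theta)$ be rational. The computation in the proof of Proposition~\ref{prop:key}, with $r=0$, and Siu's usual criterion \cite[Theorem 2.2.15]{Laz} give a number $a$ such that $\Theta-c\Phi+a\cL_l$ is big for all large $l$. We intersect with $\Gamma_m$, let $l\to\infty$, and then let $m\to\infty$. This yields $\liminf\Theta_m\cdot\Gamma\geq c\,\Phi\cdot\Gamma$. The same argument applies to $-\Theta$, which proves \eqref{eq:equid}.

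\smallskip\noindent\emph{Step 3: an effective divisor.}
Let $E$ be a prime divisor of $X$. Give each preimage $y$ of $\ord_E$ by $f^m$ the weight $w_y$ equal to its ramification index times its residue degree, divided by $d^{mn}$. The weights add up to $1$, and the coefficient of $E$ in $\Theta_m$ is $\sum_yw_y\,y(\Theta)$. By \eqref{eq:equiv},
\[a_E(\beta)=\sum_yw_y\,a_y(\beta)+d^{-mn}\ord_E\big(\mathrm{Norm}_{f^m}(u_m)\big).\]
Therefore $A\sim_\bQ\Theta_m|_X+G_m$, where the coefficient of $E$ in $G_m$ is
\[\sum_yw_y\big(a_y(\beta)-y(\Theta)\big).\]
By \eqref{eq:order}, $G_m$ is effective.

Suppose that $E\not\subset\cD$ and that $\ord_E$ is trivial on $\bC(t)$. Then $E$ is a non-invariant prime divisor of $Y$. So are its preimages, because $f$ is finite and $Y$ is normal. Hence $E$ does not occur in $G_m$.

It follows that the class of $G_m$ lies in the cone of $N^1(X)_{\mathbb R}$ spanned by the components of $\cD$ and the components of the fibers of $t$ over $\bP^1(\bC)$. All but finitely many of these fibers are irreducible. The cone is thus rational polyhedral, and in particular closed. By \eqref{eq:equid}, it contains $A-\alpha(\Theta)\Phi$. Fix a rational number $c$ with $0<c<\alpha(\Theta)$. Then $A-c\Phi$ is numerically equivalent to an effective $\bQ$-divisor.

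\smallskip\noindent\emph{Step 4: closed forms.}
We work over $\bar k\simeq\bC$. By Step 3, and since $\mathrm{Pic}^0(X)$ is divisible, there are $P\in\mathrm{Pic}^0(X)$ and $j\geq1$ such that $j(A+P)$ has two non-zero sections with ratio $t^{jc}$. Take a smooth generically finite cover of $X$ on which both sections have $j$-th roots, and on which the preimage of $\cD$ has simple normal crossings.

The roots are logarithmic $q'$-forms $\beta_0$ and $t^c\beta_0$ with values in $P$, both proportional to $\beta'$. By Fact~\ref{fact:D} they are both closed, so $\rd t\wedge\beta'=0$. This means that $\rd t\in\cJ$, a contradiction.\qed

\section{The cotangent bundle along small points}\label{sec:cot}

We return to the setting of Theorem~\ref{tm:descent}. From now on $Z$ is Zariski dense, and $F:=\bK(Y)$.

\subsection{Non-positive vector bundles}

\begin{definition}
A vector bundle $\cV$ on a model is \emph{non-positive} if, on every higher model, every subsheaf of $\cV$ has degree at most $0$.
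\end{definition}

\begin{fact}[{\cite[\S4]{GKP}}]\label{fact:tensor}
For a movable curve class on a smooth complex projective variety, the maximal slope and the minimal slope are additive under tensor products of vector bundles.
\end{fact}

A vector bundle which injects into a non-positive one is non-positive, and so is an extension of non-positive bundles. By Fact~\ref{fact:tensor}, if $\cV$ is non-positive then so is $\Lambda^2\cV$.

\begin{proposition}\label{prop:nonpos}
Let $\cV$ be a vector bundle on a model. Assume given, for general $z\in Z$, a $\bK$-linear form $\ev_z$ on the fiber $\cV_z$, such that:
\begin{enumerate}
\item for almost all $i$, it extends to a morphism $z_i^*\cV\to\cO_{\bP^1}$,
\item no non-zero rational section of $\cV$ over $F$ is killed by $\ev_z$ for general $z\in Z$.
\end{enumerate}
Then $\cV$ is non-positive.
\end{proposition}

\begin{proof}
Suppose not. Among the subsheaves of $\cV$ of positive degree, on all higher models, choose one of minimal rank. After a blow-up its saturation is a subbundle $\cG$. The determinant of the original subsheaf maps to $\det\cG$, so $\cG$ has positive degree. By minimality of the rank, every non-zero torsion-free quotient of $\cG$, on any higher model, has degree at least $\alpha(\det\cG)$. So $\cG$ has positive minimal slope on all higher models.

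By (ii), the points $z\in Z$ such that $\ev_z$ is non-zero on $\cG_z$ are Zariski dense. Each of them gives a $\bK$-point $\hat z$ of the bundle $\bP(\cG)$ of rank one quotients of $\cG$. Let $\xi$ be the tautological line bundle. The pull-back of $\xi$ by $\hat z_i$ is the image of $z_i^*\cG\to\cO_{\bP^1}$. Hence
\begin{equation}\label{eq:neg}
\xi\cdot\hat z\leq0.
\end{equation}

Let $W$ be an irreducible component of the Zariski closure of the points $\hat z$ which dominates $Y$. These points are dense in $W$, so $W$ is geometrically integral. Pass to a higher model $\cX$ over whose base $W$ is defined, and such that the closure $\cW\subset\bP(\cG)$ of $W$ is flat over $\cX$. Let $\rho:\cW\to\cX$ be the projection.

For $j$ large, $\rho_*(j\xi)$ is a quotient of $\cG^{\otimes j}$. By Fact~\ref{fact:tensor} and \eqref{eq:muxi}, we get $\mu(\xi)\geq\mu_{\min}(\cG)>0$. Proposition~\ref{prop:key} then contradicts \eqref{eq:neg}.
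\end{proof}

\subsection{The degree of the cotangent bundle}

Put $F_i:=\bC(t)(Y_i)$. The field $F$ embeds in the ultraproduct of the $F_i$. Let $\Omega$ be the $F$-subspace of the ultraproduct of the $\Omega_{F_i/\bC}$ spanned by the $\rd g$, for $g\in F$. For $a\in\bK$ we have $\rd a=a'\rd t$, and $a'\in\bK$. So $\Omega$ has dimension $n+1$, and $\Omega/F\rd t=\Omega_{F/\bK}$. The operators $\rd:\Omega\to\Lambda^2\Omega$ and $f^*:\Omega\to\Omega$ are well defined.

A form $\beta\in\Omega$ can be evaluated at a general $z\in Z$, by the rule
\[\ev_z(g_1\rd g_2):=g_1(z)\,(g_2(z))'\in\bK.\]
We have $\ev_z(f^*\beta)=\ev_{f(z)}(\beta)$. Define a decreasing sequence of $F$-subspaces by
\begin{align*}
\cJ_0&:=\{\beta\in\Omega:\ev_z(\beta)=0\text{ for general }z\in Z\},\\
\cJ_{l+1}&:=\{\beta\in\cJ_l:\rd\beta\in\cJ_l\wedge\Omega\}.
\end{align*}
They are stable under $f^*$ and do not contain $\rd t$. The sequence is eventually equal to a subspace $\cJ$, which satisfies $\rd\cJ\subset\cJ\wedge\Omega$.

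Let $\cX$ be a model and let $U$ be a subspace of $\Omega$. On a sufficiently high model, the image of $\Omega_\cX$ in $\Omega/U$ is a vector bundle, and it is then compatible with further pull-backs. We denote it by $\cQ(\cX,U)$.

\begin{lemma}\label{lm:flag}
For every model $\cX$ and every $l\geq0$, the bundle $\cQ(\cX,\cJ_l)$ is non-positive.
\end{lemma}

\begin{proof}
On $\Omega_\cX$, the form $\ev_z$ is given by the differential $z_i^*\Omega_\cX\to\Omega_{\bP^1}$ followed by division by $\rd t$. This is regular, because $\rd t$ has no zero on $\bP^1$. It factors through the locally free quotient $\cQ(\cX,\cJ_0)$. So the case $l=0$ follows from Proposition~\ref{prop:nonpos} and the definition of $\cJ_0$.

Assume the lemma holds for $l$ and for all models. On a higher model $\cX'$, let $\cN$ be the kernel of $\cQ(\cX,\cJ_{l+1})\to\cQ(\cX,\cJ_l)$. The exterior derivative induces an injective $F$-linear map
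\[\cJ_l/\cJ_{l+1}\longrightarrow\Lambda^2(\Omega/\cJ_l).\]
A local section of $\cN$ is represented by a regular $1$-form on $\cX'$, and the derivative of this form is a regular $2$-form on $\cX'$. Hence $\cN$ injects into $\Lambda^2\cQ(\cX',\cJ_l)$, which is non-positive. So $\cQ(\cX,\cJ_{l+1})$ is an extension of non-positive bundles.
\end{proof}

\begin{corollary}\label{cor:rel}
For every model $\cX$, the image $\cQ(\cX,F\rd t)$ of $\Omega_\cX$ in $\Omega_{F/\bK}$ has degree at most $0$.
\end{corollary}

\begin{proof}
Put $\cE:=\cQ(\cX,0)$, and let $\cN$ be the kernel of $\cE\to\cQ(\cX,\cJ)$. For almost all $i$, the space $\cJ$ gives a subspace of $\Omega_{F_i/\bC}$ which satisfies the hypotheses of Proposition~\ref{prop:fol}. On a high enough model $\cY_i$ of $Y_i$, the pull-back of $\cN$ is a subsheaf of $\Omega_{\cY_i}$ which spans this subspace. Thus $\alpha_i(\det\cN)\leq0$, and so $\alpha(\det\cN)\leq0$. With Lemma~\ref{lm:flag}, this gives $\alpha(\det\cE)\leq0$.

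The kernel of $\cE\to\cQ(\cX,F\rd t)$ is a line bundle containing $t^*\Omega_{\bP^1}$. The latter has degree $\lim(-2/h_i)=0$, and the conclusion follows.
\end{proof}

\subsection{The logarithmic relative canonical bundle}

We say that a model $\pi:\cX\to S$ is \emph{toroidal} if there is a simple normal crossing divisor $\Delta_S$ on $S$ such that $\Delta_\cX:=\pi^{-1}(\Delta_S)_{\mathrm{red}}$ has simple normal crossings, and $\pi$ is toroidal for these divisors. In that case $\Omega_{\cX/S}(\log)$ is a vector bundle of rank $n$. We write $\cM_\cX$ for its determinant.

By Abramovich and Karu \cite[Theorem 2.1]{AK}, every model is dominated by a toroidal one, and we may ask that $\Delta_\cX$ contain the preimage of any given divisor of the base. Their boundary may have horizontal components. These do not occur in the local monomial expression of $\pi$, so they can be discarded.

\begin{proposition}\label{prop:canon}
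For every toroidal model $\cX$, we have $\alpha(\cM_\cX)\leq0$.
\end{proposition}

\begin{proof}
Cover $\cX$ by finitely many open sets, on each of which $\pi^*\Delta_S$ has an equation $u\in\bC(S)$ and every component of $\Delta_\cX$ has an equation $g$. Each $g$ divides $u$, and $\Omega_{\cX/S}(\log)$ is generated by the regular forms and the $\rd g/g$. Fix $J\geq1$. Let $\cX_J$ be a model above $\cX$ on which all the functions $g^ju^{-l}$, for $0\leq l\leq j\leq J$, are morphisms to $\bP^1$.

Let $y$ be a divisorial valuation centered in one of the open sets, so that $0\leq y(g)\leq y(u)$. By Dirichlet's approximation theorem, there are $1\leq j\leq J$ and $0\leq l\leq j$ such that $v:=(g^ju^{-l})^{\pm1}$ satisfies
\[0\leq y(v)\leq y(u)/J\]
for a suitable sign. The function $v$ is regular at the center of $y$ on $\cX_J$, and $\rd v=\pm j\,v\,\rd g/g$ in $\Omega_{F/\bK}$.

So, at $y$, the bundle $\cQ(\cX_J,F\rd t)$ contains the product of $\Omega_{\cX/S}(\log)$ by any function of valuation at least $y(u)/J$. More precisely, each generator of $\Omega_{\cX/S}(\log)$ belongs to it after multiplication by a function of valuation at most $y(u)/J$. Taking determinants, we find that
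\[\det\cQ(\cX_J,F\rd t)+\tfrac nJ\,\pi^*\Delta_S-\cM_\cX\]
is effective. By Corollary~\ref{cor:rel}, $\alpha(\cM_\cX)\leq n\gamma(\Delta_S)/J$. Now let $J\to\infty$.
\end{proof}

\section{Semipositivity and descent}\label{sec:descent}

\subsection{Adjoint linear systems}

Let $\omega$ be the direct image on $Y$ of the canonical sheaf of a resolution. It is torsion-free of rank one and does not depend on the resolution. Set $\sH_a:=H^0(Y,\omega\otimes L^{\otimes a})$. We only consider integers $a$ so large that $\omega\otimes L^{\otimes a}$ is globally generated and $\dim\sH_a\geq2$.

A property holds for a \emph{very general} $z\in Z$ if it holds outside a countable union of proper closed subsets. Such points are Zariski dense. Indeed, let $V_1\subset V_2\subset\cdots$ be proper closed subsets and pick $z^{(j)}\in Z\setminus V_j$. If $j(i)\to\infty$ slowly enough, the sequence $z_i:=z_i^{(j(i))}$ is a small point which lies in no $V_j$.

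The next fact follows from Fujita's semipositivity theorem \cite{Fujita} by the cyclic covering construction; see \cite[Chapter 2]{Viehweg}.

\begin{fact}\label{fact:fujita}
Let $\pi:\cY\to B$ be a surjective morphism from a smooth complex projective variety to a smooth projective curve. Let $\cA$ be a semi-ample $\bQ$-divisor whose fractional part has simple normal crossing support. Then $\pi_*\cO(K_{\cY/B}+\lceil\cA\rceil)$ is a nef vector bundle, and so has non-negative degree.
\end{fact}

\begin{proposition}\label{prop:adjoint}
The space $\sH_a$ has a basis whose ratios take values in $\bk$ at very general points of $Z$.
\end{proposition}

\begin{proof}
For each $m\geq1$, choose a toroidal model $\cX_m\to S_m$ which carries $\cL_m$, such that the vertical divisor $\cL_m-\cL_0$ is supported on $\Delta_{\cX_m}$. Write $\cM_m:=\cM_{\cX_m}$. We apply Proposition~\ref{prop:key} to $\xi=-\cM_m$. Together with Proposition~\ref{prop:canon} and \eqref{eq:small}, it gives
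\begin{equation}\label{eq:eps}
(\cM_m+a\cL_m)\cdot z\leq\varepsilon_m:=1/m+a\,d^{-m}\gamma(H)
\end{equation}
for general $z\in Z$. Let $Z'$ be the set of points of $Z$ which lie in the smooth locus of $Y$, over which all the $\cX_m$ are isomorphic to $Y$, and which satisfy \eqref{eq:eps} for all $m$. It contains the very general points.

Put $b:=\dim\sH_a$. Choose $b+1$ points of $Z'$ whose images under the adjoint linear system form a frame, and let $s_1,\dots,s_b$ be a basis adapted to this frame. For a $b$-tuple $I$ of points, let $\Lambda(I)$ be the determinant of the values of the $s_j$ on $I$. By Cramer's rule, for $z\in Z'$ with $s_l(z)\neq0$,
\begin{equation}\label{eq:cross}
\frac{s_j}{s_l}(z)=\frac{\Lambda(I_1)\Lambda(I_2)}{\Lambda(I_3)\Lambda(I_4)}.
\end{equation}
Here the tuples consist of $z$ and of points of the frame, and $(I_1,I_2)$ and $(I_3,I_4)$ involve the same $2b$ points, counted with multiplicity. We now bound the degree of this element.

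Fix $m$ and $i$. Let $\tau\in\bC[t]$ be a non-constant squarefree polynomial which vanishes at the finite points of $c_i^{-1}(\Delta_{S_m})$. Let $e$ be prime to $\deg\tau$, and let $B\to\bP^1$ be the cover $x^e=\tau$. The reduced preimage $\Delta_B$ of $\Delta_{S_m}$ in $B$ has at most $\deg\tau+1$ points.

Toroidal morphisms are log smooth. This property, and the bundle of relative logarithmic forms, are preserved by normalized base change and by toroidal blow-ups \cite{Kato}. So the main component of $\cX_m\times_{S_m}B$ has a resolution $\pi:\cY\to B$ such that $\Delta_\cY:=\pi^{-1}(\Delta_B)_{\mathrm{red}}$ has simple normal crossings and
\[\cM_m=K_{\cY/B}+\Delta_\cY-\pi^*\Delta_B\quad\text{on }\cY.\]
The fractional part of $a\cL_m$ is supported on $\Delta_\cY$. Hence
\[\cN:=K_{\cY/B}+\lceil a\cL_m\rceil\leq\cM_m+a\cL_m+\pi^*\Delta_B,\]
and the difference is vertical. Each point $w$ occurring in \eqref{eq:cross} gives a section of $\pi$. The degree of $\cN$ along this section is at most
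\[e\deg w_i^*(\cM_m+a\cL_m)+\deg\tau+1.\]

The numerator and the denominator of \eqref{eq:cross} are regular sections of one and the same line bundle on $B$. This bundle is the tensor product of $(\det\pi_*\cN)^{-2}$ and of the restrictions of $\cN$ to the $2b$ sections. By Fact~\ref{fact:fujita}, $\deg\pi_*\cN\geq0$. We divide by $e$ and let $e\to\infty$. This shows that the $i$-th term of \eqref{eq:cross} has degree at most
\[2b\,\max_w\,\deg w_i^*(\cM_m+a\cL_m)\]
as a rational function of $t$. By \eqref{eq:eps}, the limit of this degree divided by $h_i$ is at most $2b\varepsilon_m$. Since $m$ is arbitrary, $(s_j/s_l)(z)\in\bk$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:descent}}

Let $F_0\subset F$ be the field of functions which take values in $\bk$ at very general points of $Z$. It is linearly disjoint from $\bK$ over $\bk$. Indeed, suppose $\sum a_jg_j=0$, with $g_j\in F_0$ and with $a_j\in\bK$ linearly independent over $\bk$. Then each $g_j$ vanishes at very general points of $Z$, so $g_j=0$.

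By Proposition~\ref{prop:adjoint}, applied to $a$ and $a+1$, we can write
\[\sH_a=s\cdot(U\otimes_\bk\bK),\qquad\sH_{a+1}=\tilde s\cdot(\tilde U\otimes_\bk\bK),\]
where $U$ and $\tilde U$ are $\bk$-subspaces of $F_0$ containing $1$.

Let $x$ be a rational section of $L$ with $x\sH_a\subset\sH_{a+1}$. Then $x$ maps $\omega\otimes L^{\otimes a}$ into $\omega\otimes L^{\otimes(a+1)}$, because the former sheaf is globally generated. As $Y$ is normal, $x$ is regular. Therefore
\[H^0(Y,L)=\frac{\tilde s}{s}\cdot\{g\in\tilde U\otimes\bK:gU\subset\tilde U\otimes\bK\}.\]
By linear disjointness, the conditions on $g$ are linear equations with coefficients in $\bk$. So $H^0(Y,L)$ has a basis whose ratios lie in $F_0$.

In the corresponding embedding, $z$ and $f(z)$ have coordinates in $\bk$ for very general $z\in Z$. The pairs $(z,f(z))$ are dense in the graph of $f$, so $Y$ and $f$ are defined over $\bk$. In \eqref{eq:approx}, the divisor $H$ can now be chosen on a model of a finitely generated subfield of $\bk$, so that $\gamma(H)=0$. The naive and the canonical heights thus differ by $o(h_i)$, and every small point has coordinates in $\bk$. Finally, the change of coordinates to any frame contained in $Z$ is defined over $\bk$.\qed

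\section{Applications over function fields}\label{sec:appl}

We use the two following results.

\begin{fact}[Fakhruddin \cite{Fakhruddin}]\label{fact:dense}
Over an algebraically closed field, the periodic points of a polarized system are Zariski dense.
\end{fact}

\begin{fact}[Gauthier--Vigny {\cite[Theorem A]{GV}}]\label{fact:GV}
Let $(Y,f,L)$ be a polarized system, with $Y$ normal and geometrically integral, over a finitely generated extension $K'$ of $\bC$. If the preperiodic points of $Y(K')$ are Zariski dense, the system is isotrivial.
\end{fact}

\subsection{Weil restriction and base change}\label{sec:weil}

Let $(X_i,f_i)$ be a sequence of systems over fields $K_i$, as in Theorem~\ref{tm:A}, with fixed $N,\delta,d,D$. We may assume that $[K_i:\bC(t)]=D$. Let $R_i$ be the Weil restriction of $X_i$ to $\bC(t)$, and let $g_i$ be the induced endomorphism.

Over an algebraic closure, $(R_i,g_i)$ is the product of the $D$ conjugates of $(X_i,f_i)$. The Segre embedding descends to $\bC(t)$; it has bounded degree and polarizes $g_i$. We have $R_i(\bC(t))=X_i(K_i)$, and the canonical heights agree. The projection $p_i:R_i\times_{\bC(t)}K_i\to X_i$ satisfies $p_i\circ g_i=f_i\circ p_i$. We thus get a polarized system $(R,g)$ over $K^*$, and a morphism $p$ over the ultraproduct of the $K_i$.

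Let $\Sigma\subset R(K^*)$ satisfy $g(\Sigma)\subset\Sigma$. The closures of the sets $g^m(\Sigma)$ decrease, so they are equal to a fixed closed set $V'$ for $m$ large. The map $g$ permutes the components of $V'$. Each of them has a dense set of points of $\Sigma$, and so is geometrically integral.

Given a component of positive dimension and period $\ell$, we denote by $(Y,\tilde g,L)$ its normalization, the lift of $g^\ell$, and a very ample multiple of the polarization. We call this a \emph{periodic piece} of $\Sigma$. The points of $\Sigma$ which lie in the normal locus lift to a dense subset of $Y(K^*)$.

Finally, the substitution $x_i(t)\mapsto x_i(t^i)$ is a field embedding of $K^*$ in itself. It multiplies the $i$-th heights by $i$ and preserves Zariski density. When $h_i\geq1$, it allows us to assume that $h_i\to\infty$.

\subsection{Proof of Theorem~\ref{tm:A}}

Suppose that $(X_i,f_i)$ is a counterexample for $C=i$. Let $\Sigma$ be the set of $z\in R(K^*)$ with $\hat h_{g_i}(z_i)=0$ for almost all $i$. Let $(Y,\tilde g,L)$ be a periodic piece of $\Sigma$.

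The points of $Y(K^*)$ whose terms have canonical height $0$ form a dense set $\Sigma_Y$. Choose a frame in $\Sigma_Y$ for the embedding given by $L$. In the corresponding coordinates, let $h_i$ be the largest naive height of a point of $Y_i(\bC(t))$ of canonical height $0$. This maximum exists, since these heights are bounded integers.

Assume that $h_i\geq1$ for almost all $i$. After the substitution of \S\ref{sec:weil}, we have $h_i\to\infty$. The points of $\Sigma_Y$ have coordinates in $\bK$. They are dense and $\tilde g(\Sigma_Y)\subset\Sigma_Y$, so $Y$ and $\tilde g$ are defined over $\bK$. By Theorem~\ref{tm:descent}, all the points of $\Sigma_Y$ have coordinates in $\bk$. This is absurd for a point whose $i$-th term has height $h_i$.

Hence $h_i=0$ for almost all $i$, and the points of $\Sigma_Y$ have constant coordinates. By density, $Y_i$ and $\tilde g_i$ are defined over $\bC$ for almost all $i$.

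Put $V_i:=p_i(V'_i)$. For almost all $i$, this set has bounded degree and satisfies $f_i(V_i)=V_i$. Moreover, for an integer $m$ independent of $i$, it contains $f_i^m(z)$ for every $z\in X_i(K_i)$ of canonical height $0$. A component of $V_i$ of positive dimension is the image of some $Y_i$. By Fact~\ref{fact:dense} the preperiodic points of $Y_i(\bC)$ are dense, and their images are $K_i$-rational preperiodic points. By Fact~\ref{fact:GV}, applied to its normalization, this component is isotrivial. So $V_i$ satisfies the theorem with $C=i$ when $i$ is large, a contradiction.

For the last assertion, $V$ has at most $C$ points, and the fibers of $f^C$ have at most $\delta d^{CN}$ points.\qed

\subsection{Proof of Corollary~\ref{cor:B}}

Let $z$ be preperiodic with $\gon(K(z))\leq D$, and apply Theorem~\ref{tm:A} over $K(z)$. Then $f^C(z)$ lies in an isotrivial subvariety of degree at most $C$ which is fixed by $f^{C!}$. This subvariety is not $\bP^N$: otherwise the preperiodic points would be dense over a finite extension of $K$, and $f$ would be isotrivial by Fact~\ref{fact:GV}.

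The subvarieties of $\bP^N_{\bar K}$ of degree at most $C$ fixed by $f^{C!}$ form a constructible subset of a Chow variety. By Fact~\ref{fact:dense}, they are all defined over the algebraic closure of the field generated over $\bQ$ by the coefficients of $f$. This field is countable and $\bar K$ is not, so there are finitely many such subvarieties. This proves the first assertion.

Under the hypothesis of the second assertion, $f^C(z)$ is a fixed point of $f^{C!}$. The number of such $z$ is bounded by B\'ezout's theorem.\qed

\subsection{Proof of Theorem~\ref{tm:C}}

Suppose that $f_i$ is a counterexample for $c=1/i$ and $C=i$. Put $h_i:=h_{\mathrm M}(f_i)\geq1$, and let $\Sigma$ be the set of $z\in R(K^*)$ with $\hat h_{g_i}(z_i)=o(h_i)$.

If the closure $V$ of $p(\Sigma)$ is not $\bP^N$, then for almost all $i$ the set $V_i$ has bounded degree, satisfies $f_i(V_i)\subset V_i$, and contains every rational point of canonical height at most $h_i/i$. This contradicts the choice of $f_i$. So $p(\Sigma)$ is dense, and some periodic piece $(Y,\tilde g,L)$ of $\Sigma$ maps onto $\bP^N$. As before, we may assume $h_i\to\infty$.

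In the ultrapower of $\overline{\bC(t)}$, let $\bK'$ and $\bk'$ be the sets of elements of height $O(h_i)$ and $o(h_i)$. Both are algebraically closed fields, and $\bK'\cap K^*=\bK$.

The $D$ conjugates of $f=(f_i)$ define points of $\mathrm M_d^N(\bK')$. They are therefore conjugate to endomorphisms defined over $\bK'$. In these coordinates on $R\simeq(\bP^N)^D$, small points are defined over $\bK'$. Since they are dense in the component normalized by $Y$, the system $(Y,\tilde g,L)$ has a model over $\bK'$, and its small points are $\bK'$-points of this model.

Now embed $Y$ over $K^*$, using a frame of small points. The coordinates of small points then lie in $\bK'\cap K^*=\bK$. So $Y$ and $\tilde g$ are defined over $\bK$. By Theorem~\ref{tm:descent}, they are defined over $\bk$.

The field $\bk'$ is isomorphic to $\bC$. Let $K'$ be a finitely generated extension of $\bk'$ over which $f$ and the map $Y\to\bP^N$ are defined. By Fact~\ref{fact:dense}, the preperiodic points of $Y(\bk')$ are dense. Their images form a dense set of preperiodic points of $f$ in $\bP^N(K')$. By Fact~\ref{fact:GV}, $f$ is conjugate to an endomorphism defined over $\bk'$. Thus $h_{\mathrm M}(f_i)=o(h_i)$, which contradicts the definition of $h_i$.\qed

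\end{document}
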